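\documentclass[11pt,twoside]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\conf}{\mathrm{conf}}

\begin{document}

\title{Large data dynamics of semilinear wave equations\\ with time-dependent scale-invariant damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the global solutions of $\p_t^2u-\Delta u+\frac{\mu}{t}\p_tu=|u|^p$ with compactly supported data of finite energy. No smallness or symmetry is assumed. Let $n\ge3$, $\mu\ge0$, and let $p$ be energy subcritical and larger than both the conformal exponent $\frac{n+\mu+3}{n+\mu-1}$ and the Fujita exponent. Then every solution either blows up in finite time, or decays faster than the self-similar rate, or converges to one positive self-similar solution. All three behaviors occur. If also $p<\frac{n+3}{n-1}$, the first two are stable and the third separates them. For the nonlinearity $|u|^{p-1}u$ we obtain a resolution into Lorentz transforms of self-similar solutions along every sequence of times. The classification includes the undamped equation $\mu=0$. The proof is based on a change of variables that turns the problem into a damped Klein--Gordon equation on a weighted hyperbolic space.
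\end{abstract}

\noindent{\bf Keywords:} Scale-invariant damping, large data, self-similar solution, soliton resolution, hyperbolic space, \L ojasiewicz inequality

\smallskip
\noindent{\bf Mathematics Subject Classification:} 35L71, 35B40, 35C06, 35Q05

\tableofcontents

\section{Introduction}

\subsection{Setting of the problem and statement of the main result}

This paper is about the Cauchy problem
\begin{equation}\label{eq:main}
\left\{
\begin{aligned}
&\p_t^2u-\Delta u+\frac{\mu}{t}\,\p_tu=f(u), &&(t,x)\in(1,\infty)\times\R^n,\\
&u(1,x)=u_0(x),\quad \p_tu(1,x)=u_1(x),
\end{aligned}\right.
\end{equation}
where $n\ge3$, $\mu\ge0$, $p>1$, and $f(u)=|u|^p$ or $f(u)=|u|^{p-1}u$. All functions are real valued. The equation is invariant under $u\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$.

Most of the literature on \eqref{eq:main} concerns small data and $f(u)=|u|^p$. When $\mu=0$, global existence is governed by the Strauss exponent $p_s(n)$, the positive root of $(n-1)p^2-(n+1)p-2=0$; see \cite{GLS,Ta}. For large $\mu$, D'Abbicco \cite{DA} obtained global solutions above the Fujita exponent $p_f(n)=1+\frac2n$. The work of D'Abbicco, Lucente and Reissig \cite{DLR} and the blowup theorem of Ikeda and Sobajima \cite{IS} point to $\max\{p_s(n+\mu),p_f(n)\}$ as the dividing exponent in general. For $n\ge3$ and $\mu\in(0,1)\cup(1,2)$, He, Sun and Zhang \cite{HSZ} treat the range $p_s(n+\mu)<p\le p_{\conf}(n,\mu)$, where
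\[
p_{\conf}(n,\mu)=\frac{n+\mu+3}{n+\mu-1}.
\]
Larger powers, and the case $n=2$, are studied in \cite{HLY,LWY,LY1}. The case $n=3$, $\mu\ge\frac{14}5$ was recently completed by Li and Yin \cite{LY2}.

These theorems say that small solutions decay. Solutions of negative energy blow up. It is natural to ask what lies in between, and more generally what an arbitrary global solution looks like. For the heat equation with nonnegative, rapidly decaying data, the borderline solutions are asymptotically self-similar, see Kavian \cite{Kav} and Kawanago \cite{Kaw}. For the undamped wave equation, classification results of this kind concern mainly the energy critical power. There soliton resolution was proved for radial data in $\R^3$ by Duyckaerts, Kenig and Merle \cite{DKM}, and for general bounded solutions, along a sequence of times, in \cite{DJKM}. Less is known below that power. For $n=3$ and $3<p<5$, Duyckaerts and Yang \cite{DY} showed that a radial solution scatters unless its critical Sobolev norm diverges. For the conformal power $p=3$, global solutions with self-similar decay were observed numerically in \cite{BZ} and constructed in \cite{DZ,DN}.

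We describe all global solutions with compactly supported data under the assumption
\begin{equation}\label{eq:range}
\max\{p_{\conf}(n,\mu),\,p_f(n)\}<p<\frac{n+2}{n-2}.
\end{equation}
We know of no earlier result of this type in the range \eqref{eq:range}, for any $\mu\ge0$.

Let $X_R$ be the space of pairs in $H^1(\R^n)\times L^2(\R^n)$ supported in $\{|x|\le R\}$. By a solution we mean an energy solution: $(u,\p_tu)$ is continuous with values in $H^1\times L^2$, and $u\in L^{2(n+1)/(n-2)}_{\rm loc}$ in space-time. Each datum in $X_R$ generates a unique maximal solution (Lemma \ref{lem:local}). Put
\[
N=n+\mu,\qquad k=\frac2{p-1},\qquad k_0=\min\Big\{\frac{N-1}2,\,n\Big\},\qquad \sigma=\frac{N-1}2-k .
\]
The lower bound in \eqref{eq:range} says exactly that $k<k_0$. In particular $\sigma>0$.

Fix $t_*\ge0$ with $R<1+t_*$, and define
\begin{equation}\label{eq:change}
t+t_*=e^\tau\cosh r,\qquad x=e^\tau\sinh r\;\omega,\qquad w=e^{k\tau}u .
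\end{equation}
We regard $(r,\omega)$ as polar coordinates about a point $o$ of the hyperbolic space $\HH^n$. On $\HH^n$ we use
\[
dm=\cosh^\mu r\,d{\rm vol},\qquad \Delta_m=\Delta_{\HH^n}+\mu\tanh r\,\p_r,\qquad L=-\Delta_m-k(N-1-k).
\]
We write $\|\cdot\|_s$ for the norm of $L^s(dm)$ and $\la\cdot,\cdot\ra$ for the pairing of $L^2(dm)$. By Lemma \ref{lem:coer}, $\|v\|_V^2=\la Lv,v\ra$ defines an equivalent norm on $V=H^1(\HH^n,dm)$. For $\vec w=(w,w_\tau)$ let $\|\vec w\|^2=\|w\|_V^2+\|w_\tau\|_2^2$.

A \emph{profile} is a nonzero $Q\in V$ with $LQ=f(Q)$. It defines a self-similar solution
\[
u_Q=(t^2-|x|^2)^{-k/2}Q(r,\omega),\qquad \tanh r=|x|/t,
\]
of the equation in the cone $\{|x|<t\}$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, $\mu\ge0$, $f(u)=|u|^p$, and assume \eqref{eq:range}. For every $(u_0,u_1)\in X_R$, the solution of \eqref{eq:main} has exactly one of the following properties.
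\begin{itemize}
\item[\rm(B)] It blows up in finite time.
\item[\rm(D)] It is global, and $\|\vec w(\tau)\|\le C_\eta e^{-\eta\tau}$ for every $\eta<k_0-k$.
\item[\rm(S)] It is global, and there is a positive profile $Q$ such that
\[
\|w(\tau)-Q\|_V+\|w_\tau(\tau)\|_2\to0\qquad\text{as }\tau\to\infty .
\]
\end{itemize}
In case {\rm(S)}, $\lambda^ku(\lambda t,\lambda x)\to u_Q$ in $H^1_{\rm loc}(\{|x|<t\})$ as $\lambda\to\infty$, and $u_Q$ is bounded above and below by positive multiples of $t^{-k}(1-|x|^2/t^2)^{\sigma}$. If $\mu=0$, then $u_Q$ is a Lorentz transform of one radial solution that depends only on $n$ and $p$.
\end{theorem}

In case (D) the same rescalings tend to zero, so the three classes do not depend on $t_*$. We denote the corresponding subsets of $X_R$ by $\mathcal B$, $\mathcal D$ and $\mathcal S$.

\begin{theorem}\label{thm:phase}
Keep the assumptions of Theorem \ref{thm:main}.
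\begin{itemize}
\item[\rm(a)] The set $\mathcal D$ is open and contains $0$. The set $\mathcal B$ is nonempty, and $\mathcal S$ is nonempty if $R\ge1$.
\item[\rm(b)] If also $p<\frac{n+3}{n-1}$, then $\mathcal B$ is open. Hence every path from $\mathcal D$ to $\mathcal B$ meets $\mathcal S$. In particular, if $\int|u_0|^pu_0\,dx>0$, there is $\ve^*\in(0,\infty)$ such that $\ve(u_0,u_1)\in\mathcal D$ for $0\le\ve<\ve^*$ and $\ve^*(u_0,u_1)\in\mathcal S$.
\end{itemize}
\end{theorem}

The hypothesis of (b) is compatible with \eqref{eq:range} exactly when $\mu>0$. For the odd nonlinearity profiles may change sign, and we have the following form of soliton resolution.

\begin{theorem}\label{thm:odd}
Let $n\ge3$, $\mu\ge0$, $f(u)=|u|^{p-1}u$, and assume \eqref{eq:range}. Let $u$ be a global solution with data in $X_R$. Then either {\rm(D)} holds, or every sequence $\tau_j\to\infty$ has a subsequence along which
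\begin{equation}\label{eq:res}
\Big\|w(\tau_j)-\sum_{i=1}^JQ^i\circ\Lambda^i_j\Big\|_V+\|w_\tau(\tau_j)\|_2\to0
\end{equation}
with $J\ge1$. Here the $Q^i$ are profiles, the $\Lambda_j^i$ are isometries of $\HH^n$, and the mutual distances of the points $(\Lambda^i_j)^{-1}o$ tend to infinity. If $\mu>0$, then $J=1$ and $\Lambda_j^1$ is the identity.
\end{theorem}

\subsection{Proof of the main theorem}

Let $s=t+t_*$. In the variables \eqref{eq:change} the Minkowski metric is $e^{2\tau}(d\tau^2-g_{\HH^n})$, and $s^\mu\,ds\,dx=e^{(N+1)\tau}d\tau\,dm$. Therefore
\[
\p_s^2-\Delta+\frac\mu s\p_s=e^{-2\tau}\big(\p_\tau^2+(N-1)\p_\tau-\Delta_m\big),\qquad
\p_s=e^{-\tau}(\cosh r\,\p_\tau-\sinh r\,\p_r).
\]
Since $kp=k+2$, problem \eqref{eq:main} becomes
\begin{equation}\label{eq:KG}
w_{\tau\tau}+2\sigma w_\tau+Lw=f(w)+g,
\end{equation}
where $g=-e^\tau(\frac\mu t-\frac\mu s)\big(\cosh r\,(w_\tau-kw)-\sinh r\,w_r\big)$. We have $0\le\frac\mu t-\frac\mu s\le Cs^{-2}$, and so
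\begin{equation}\label{eq:g}
\|g(\tau)\|_2\le Ce^{-\tau}\|\vec w(\tau)\|.
\end{equation}
Note that $g=0$ if $t_*=0$ or $\mu=0$. For both nonlinearities, $f(v)v/(p+1)$ is a primitive of $f$. We set
\[
P(v)=\int f(v)v\,dm,\qquad \E(v)=\frac12\|v\|_V^2-\frac{P(v)}{p+1},\qquad E(\tau)=\E(w)+\frac12\|w_\tau\|_2^2 .
\]

A solution with data in $X_R$ is supported in $\{s-|x|\ge1+t_*-R\}$, and $1+t_*-R>0$. For $\tau\ge\tau_0:=\log(2+t_*)$, each hyperboloid $\{\tau={\rm const}\}$ therefore meets this set in a compact subset of $\{t>1\}$. If $u$ is global, Lemma \ref{lem:local} shows that $\vec w\in C([\tau_0,\infty);V\times L^2(dm))$ and
\begin{equation}\label{eq:energy}
E'=-2\sigma\|w_\tau\|_2^2+\la g,w_\tau\ra .
\end{equation}
It thus suffices to study \eqref{eq:KG}.

\begin{theorem}\label{thm:KG}
Assume \eqref{eq:range}, and let $\vec w\in C([\tau_0,\infty);V\times L^2(dm))$ satisfy \eqref{eq:KG}--\eqref{eq:energy}.
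\begin{itemize}
\item[\rm(a)] $E(\tau)$ has a finite limit $E_\infty$. Every sequence $\tau_j\to\infty$ has a subsequence satisfying \eqref{eq:res} with some $J\ge0$, and $E_\infty=\sum_i\E(Q^i)$. If $\mu>0$, then $J\le1$ and no isometry is needed.
\item[\rm(b)] If $f(w)=|w|^p$, then $\vec w(\tau)\to(Q,0)$, where $Q$ is zero or a profile.
\item[\rm(c)] If $\vec w(\tau)\to0$, then $\|\vec w(\tau)\|\le C_\eta e^{-\eta\tau}$ for every $\eta<k_0-k$.
\end{itemize}
\end{theorem}

We also use the following known result on profiles of the undamped equation.

\begin{proposition}[Mancini--Sandeep \cite{MS}, Ganguly--Sandeep \cite{GS}]\label{prop:MS}
Let $n\ge3$, $1<p<\frac{n+2}{n-2}$ and $\lambda<\frac{(n-1)^2}4$. The equation $-\Delta_{\HH^n}Q-\lambda Q=Q^p$ has a positive radial solution $Q_o\in H^1(\HH^n)$, and its positive $H^1$ solutions are exactly the translates $Q_z$ of $Q_o$ centered at $z\in\HH^n$. The kernel of $-\Delta_{\HH^n}-\lambda-pQ_z^{p-1}$ in $H^1$ is spanned by the $n$ derivatives of $Q_z$ with respect to $z$.
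\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:odd}]
Let $u$ be global. If $f=|u|^p$, parts (b) and (c) of Theorem \ref{thm:KG} give (D) or (S). The positivity of $Q$ and the bounds on $u_Q$ follow from Lemma \ref{lem:comp}(iii), because $\cosh^{-2}r=1-|x|^2/t^2$. The convergence of the rescalings follows from
\[
\lambda^ku(\lambda s-t_*,\lambda x)=e^{-k\tau}w(\tau+\log\lambda)
\]
and the continuity of translations in $H^1_{\rm loc}$. The last assertion of Theorem \ref{thm:main} follows from Proposition \ref{prop:MS}, since isometries of $\HH^n$ are Lorentz transformations.

Now let $f=|u|^{p-1}u$. Every profile has $\E(Q)=\frac{p-1}{2(p+1)}\|Q\|_V^2>0$. If $E_\infty=0$, then $J=0$ for every sequence in (a), so $\vec w\to0$ and (c) applies. Otherwise $J\ge1$ for every sequence.
\end{proof}

\subsection{Some remarks}

\begin{remark}
The exponents in \eqref{eq:range} have a direct meaning in \eqref{eq:KG}. The condition $p>p_{\conf}(n,\mu)$ makes the friction $2\sigma$ positive, and $p>p_f(n)$ then makes $L$ coercive. For $\mu\ge n+1$ we cover all energy subcritical powers above $p_f(n)$. For $\mu<n+1$ we do not obtain a large data classification when $p\le p_{\conf}(n,\mu)$. There the friction vanishes or has the opposite sign.
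\end{remark}

\begin{remark}
For $\mu=0$, Theorem \ref{thm:main} concerns $\p_t^2u-\Delta u=|u|^p$ with $\frac{n+3}{n-1}<p<\frac{n+2}{n-2}$, for instance $3<p<5$ in $\R^3$. For $\mu>0$ each solution selects a single profile, but we do not prove that the positive profile is unique. In Theorem \ref{thm:odd} we do not prove that the profiles are independent of the subsequence.
\end{remark}

\begin{remark}
The small data theory of \cite{HSZ} is set in weighted spaces contained in $L^{p+1}(t^\mu\,dt\,dx)$. For large times, the $(p+1)$-th power of this norm is comparable to $\int e^{2\sigma\tau}\|w\|_{p+1}^{p+1}d\tau$. If $\mu\le n+1$, then $k_0-k=\sigma$, so the integral is finite in case {\rm(D)} and infinite in case {\rm(S)}.
\end{remark}

\subsection{Sketch for the proof of Theorem \ref{thm:KG}}

Hyperbolic coordinates were used for small data by Tataru \cite{Ta}, and for defocusing equations above the conformal power by Shen \cite{Sh}. Profiles for $\mu=0$ were studied by Kavian and Weissler \cite{KW}. The energy $E$ is the forward counterpart of the Lyapunov functional of Antonini--Merle \cite{AM} and Merle--Zaag \cite{MZ}, which governs blowup below the conformal power. Our strategy follows the theory of damped Klein--Gordon equations on $\R^n$, see Feireisl \cite{Fe} and Burq, Raugel and Schlag \cite{BRS}. There are three steps.

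First, we show that global solutions are bounded. Bounds on time averages come from the arguments of Levine \cite{Le} and Cazenave \cite{Caz}, with the energy corrected as in Hamza--Zaag \cite{HZ} to absorb $g$. We then observe that the potential energy varies slowly once the dissipation is small. This gives a pointwise bound for all subcritical $p$.

Second, we average $w$ over unit time intervals. The averages form a Palais--Smale sequence for $\E$, and the error is linear in the square root of the dissipation. This replaces the modified energy of Haraux--Jendoubi \cite{HJ}.

Third, for $f=|w|^p$ we prove a one-sided gradient inequality along Palais--Smale sequences. For $\mu>0$ we use Simon's reduction \cite{Si}. Although $f$ is not analytic, $\E$ is analytic on a space of functions dominated by the profile; compare \cite{FS,Ch}. For $\mu=0$ several profiles may separate from each other. An algebraic inequality shows that their interaction lowers the energy, and this rules out such configurations. The analogous effect on $\R^n$ is studied in \cite{CMY}.

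Section 2 collects the basic estimates. Section 3 contains the first two steps and Section 4 the third. Theorem \ref{thm:KG} is proved in Section 5 and Theorem \ref{thm:phase} in Section 6. The local theory is in the appendix. We assume \eqref{eq:range} throughout.

\section{Basic Estimates}

\subsection{The operator $L$}

Let $\psi_b=\cosh^{-b}r$. This function belongs to $V$ when $b>\frac{N-1}2$. A direct computation gives
\begin{equation}\label{eq:psi}
-\Delta_m\psi_b=b(N-1-b)\psi_b+b(b+1-\mu)\psi_{b+2}.
\end{equation}

\begin{lemma}\label{lem:coer}
For $v\in V$,
\[
\int|\nabla v|^2dm\ge k_0(N-1-k_0)\|v\|_2^2 .
\]
The space $V$ embeds into $L^s(dm)$ for $2\le s\le\frac{2n}{n-2}$. If $\mu>0$, the embedding into $L^{p+1}(dm)$ is compact.
\end{lemma}

\begin{proof}
Take $b=N-1-k_0=\max\{\frac{N-1}2,\mu-1\}$ in \eqref{eq:psi}. Then $-\Delta_m\psi_b\ge k_0(N-1-k_0)\psi_b$. Multiplying by $v^2/\psi_b$ and integrating gives the inequality for $v\in C_c^\infty$, hence for $v\in V$.

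The weight $\cosh^\mu r$ is comparable to a constant on each unit ball $B$. If $B$ is at distance $\rho$ from $o$, the Sobolev inequality gives
\begin{equation}\label{eq:ball}
\int_B|v|^s\,dm\le C(\cosh\rho)^{-\mu(s-2)/2}\,\|v\|_{H^1(B,dm)}^s .
\end{equation}
Sum over a covering with bounded overlap. Compactness follows from Rellich's theorem and the decay of the factor in \eqref{eq:ball}.
\end{proof}

Since $k<k_0\le\frac{N-1}2$, we have $k(N-1-k)<k_0(N-1-k_0)$. Thus $L:V\to V^*$ is coercive. Testing with the negative part shows that $Lv\ge0$ implies $v\ge0$.

We record some consequences of Lemma \ref{lem:coer}. There is $\vartheta\in(0,1)$ with
\begin{equation}\label{eq:interp}
\|v\|_{p+1}\le C\|v\|_2^{\vartheta}\|v\|_V^{1-\vartheta}.
\end{equation}
On bounded sets of $L^{p+1}$, the map $v\mapsto f(v)\in L^{(p+1)/p}\subset V^*$ is Lipschitz, and $v\mapsto f'(v)\in L^{(p+1)/(p-1)}$ is uniformly continuous. Hence $\E\in C^2(V)$, with $\E'(v)=Lv-f(v)$, and $\E''$ is bounded and uniformly continuous on bounded sets. We write $\|\cdot\|_*$ for the norm of $V^*$. Let $M_0>0$ be the largest constant such that
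\begin{equation}\label{eq:M0}
\|v\|_{p+1}^{p+1}\le M_0^{1-p}\|v\|_V^{p+1}\qquad(v\in V).
\end{equation}
A profile satisfies $\|Q\|_V^2=P(Q)$, so $\|Q\|_V\ge M_0$.

\begin{lemma}\label{lem:comp}
Let $a=N-1-k=k+2\sigma$.
\begin{itemize}
\item[\rm(i)] If $|h|\le\psi_{a+\delta}$ with $\delta>0$, then $|L^{-1}h|\le C_\delta\psi_a$.
\item[\rm(ii)] Let $v\in V$ be continuous with $|Lv|\le W(|v|+\psi_a)$, where $W$ is bounded and tends to $0$ at infinity. Then $|v|\le C_b\psi_b$ for all $b<a$. If $W\le C\psi_\delta$ for some $\delta>0$, then $|v|\le C\psi_a$.
\item[\rm(iii)] If $f(v)=|v|^p$, every profile satisfies $c\psi_a\le Q\le C\psi_a$ with $c>0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{eq:psi},
\[
L\psi_b=(b-k)(a-b)\psi_b+b(b+1-\mu)\psi_{b+2},\qquad L\psi_a=a(n-k)\psi_{a+2},
\]
and $n-k>0$. For large $A$ it follows that $L(A\psi_a-\psi_{a+\delta})\ge\delta(a+\delta-k)\psi_{a+\delta}$. This proves (i).

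For (ii), let $\frac{N-1}2<b<a$. Choose $\epsilon>0$ and $r_1$ such that $L-\epsilon$ is coercive, and such that $L\psi_b\ge2\epsilon\psi_b$ and $W\le\epsilon$ for $r\ge r_1$. By Kato's inequality, for $A\ge1$,
\[
(L-\epsilon)|v|\le\epsilon\psi_a\le(L-\epsilon)(A\psi_b)\qquad\text{in }\{r>r_1\}.
\]
Take $A$ so large that $|v|\le A\psi_b$ for $r\le r_1$, and test with $(|v|-A\psi_b)_+$. This gives $|v|\le A\psi_b$. If $W\le C\psi_\delta$, choose $b>a-\delta$ and apply (i).

In (iii), $LQ\ge0$ gives $Q\ge0$. Since $p$ is subcritical, local elliptic estimates on unit balls show that $Q$ is $C^2$ and tends to $0$ at infinity. By the strong maximum principle $Q>0$. Apply the two assertions of (ii) in turn with $W=Q^{p-1}$ to get the upper bound. For the lower bound, note that $L(\psi_a+\psi_{a+1})\le0$ for large $r$, and compare $Q$ with a small multiple of this function.
\end{proof}

\subsection{Concavity and slow variation}

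The next lemma is Levine's argument \cite{Le}, in a form that serves both \eqref{eq:main} and \eqref{eq:KG}.

\begin{lemma}\label{lem:levine}
Let $b\ge0$ be $C^1$ and nonincreasing on $[t_1,\infty)$, and let $c_0,c_1>0$. There is no $C^1$ curve $v$ in a Hilbert space, defined on $[t_1,\infty)$, such that $y=\frac12\|v\|^2$ has a locally absolutely continuous derivative and
\[
y''+by'\ge(2+c_0)\Big(\|v'\|^2+\int_{t_1}^tb\|v'\|^2\Big)+c_1 .
\]
\end{lemma}

\begin{proof}
Let $c_2=b(t_1)y(t_1)$, and define $Y$ by $Y(t_1)=y(t_1)$ and $Y'=y'+\int_{t_1}^tby'+c_2$. Since $b'\le0$, we have $Y'\ge y'+by$, and hence $Y\ge y+\int_{t_1}^tby$. By the Cauchy--Schwarz inequality,
\[
(Y'-c_2)^2\le2Y\Big(\|v'\|^2+\int_{t_1}^tb\|v'\|^2\Big)\le\frac2{2+c_0}YY''.
\]
As $Y''\ge c_1$, we have $Y'\to\infty$. So $YY''\ge(1+c_0/4)(Y')^2$ for large $t$. Then $Y^{-c_0/4}$ is positive, concave and strictly decreasing on a half line, which is impossible.
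\end{proof}

For a solution of \eqref{eq:KG} put $y=\frac12\|w\|_2^2$ and $z=y'+2\sigma y$. Pairing the equation with $w$ gives
\begin{equation}\label{eq:virial}
\begin{aligned}
z'&=\|w_\tau\|_2^2-\|w\|_V^2+P(w)+\la g,w\ra\\
&=2\|w_\tau\|_2^2+\frac{p-1}2\|\vec w\|^2-(p+1)E+\la g,w\ra .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:slow}
Suppose that $0\le\tau''-\tau'\le1$ and $\|\vec w(\tau')\|,\|\vec w(\tau'')\|\le M$. Then
\[
\big|\|\vec w(\tau'')\|^2-\|\vec w(\tau')\|^2\big|\le2|E(\tau'')-E(\tau')|+C_M\Big(\int_{\tau'}^{\tau''}\|w_\tau\|_2^2\Big)^{\vartheta/2}.
\]
\end{lemma}

\begin{proof}
We have $\|\vec w\|^2=2E+\frac2{p+1}P(w)$. By \eqref{eq:interp},
\[
|P(w(\tau''))-P(w(\tau'))|\le C_M\|w(\tau'')-w(\tau')\|_2^\vartheta .
\]
Now write the difference as the integral of $w_\tau$.
\end{proof}

\section{Boundedness and time averages of global solutions}

In this section $w$ satisfies the hypotheses of Theorem \ref{thm:KG}, with either nonlinearity.

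\subsection{Boundedness}

\begin{proposition}\label{prop:bdd}
We have $\int_{\tau_0}^\infty\|w_\tau\|_2^2\,d\tau<\infty$ and $\sup_\tau\|\vec w(\tau)\|<\infty$. Moreover $E(\tau)$ has a finite limit $E_\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. The dissipation is finite.}
Let $c_0=\frac{p-1}4$. There is $C_1$ with $|z|\le C_1\|\vec w\|^2$. Choose $\theta\in(0,1)$ with $\theta C_1\le c_0/2$, and put
\[
H=E-e^{-\theta\tau}z .
\]
By \eqref{eq:virial} and \eqref{eq:g}, for all $\tau$ beyond some $\tau_1$,
\begin{equation}\label{eq:zH}
z'\ge2\|w_\tau\|_2^2+c_0\|\vec w\|^2-(p+1)H .
\end{equation}
Also $H'=E'+\theta e^{-\theta\tau}z-e^{-\theta\tau}z'$. Use \eqref{eq:energy}, \eqref{eq:g} and \eqref{eq:zH}. After increasing $\tau_1$ we get
\begin{equation}\label{eq:H}
H'\le-2\sigma\|w_\tau\|_2^2-\frac{c_0}4e^{-\theta\tau}\|\vec w\|^2+(p+1)e^{-\theta\tau}H .
\end{equation}

Suppose that $H(\tau_2)<0$ for some $\tau_2\ge\tau_1$. Then $H$ stays negative, and
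\[
-H(\tau)\ge|H(\tau_2)|+2\sigma\int_{\tau_2}^\tau\|w_\tau\|_2^2 .
\]
Since $p+1\ge2+c_0$, inserting this in \eqref{eq:zH} contradicts Lemma \ref{lem:levine} with $b=2\sigma$. Hence $H\ge0$ on $[\tau_1,\infty)$.

By \eqref{eq:H} and Gronwall's inequality, $H$ is bounded. Integrating \eqref{eq:H} then gives
\[
\int_{\tau_1}^\infty\big(\|w_\tau\|_2^2+e^{-\theta\tau}\|\vec w\|^2\big)d\tau<\infty .
\]
By \eqref{eq:energy} and \eqref{eq:g}, $E'$ is integrable, so $E$ converges.

\emph{Step 2. Bounds on unit intervals.}
As $E$ is bounded, \eqref{eq:virial} yields for large $\tau$
\begin{equation}\label{eq:z2}
z'\ge c_0\|\vec w\|^2-C\ge c|z|-C .
\end{equation}
If $z$ exceeded $C/c$ at such a time, it would grow exponentially afterwards. But Step 1 gives $y=O(\tau)$, so $\int_\tau^{\tau+1}z=O(\tau)$. Thus $z$ is bounded above. It is bounded below because $z'>0$ whenever $z<-C/c$. Integrating \eqref{eq:z2}, we find $M$ such that every sufficiently late unit interval contains a time with $\|\vec w\|\le M$.

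\emph{Step 3. The pointwise bound.}
If $\|\vec w\|$ were unbounded, by continuity there would be arbitrarily large $\tau''$ with $\|\vec w(\tau'')\|=M+1$. Pick $\tau'\in[\tau''-1,\tau'']$ with $\|\vec w(\tau')\|\le M$. By Step 1 the right side in Lemma \ref{lem:slow} tends to zero, while the left side is at least $1$. This is a contradiction.
\end{proof}

\subsection{Time averages}

Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$. For large integers $j$ let $\chi_j=\chi(\cdot-j)$ and
\[
\bar w_j=\int\chi_jw\,d\tau,\qquad d_j=\Big(\int_j^{j+1}\|w_\tau\|_2^2\,d\tau\Big)^{1/2}+e^{-j}.
\]
By Proposition \ref{prop:bdd}, $(\bar w_j)$ is bounded in $V$ and $\sum d_j^2<\infty$.

\begin{proposition}\label{prop:avg}
We have
\begin{equation}\label{eq:avg}
\|\E'(\bar w_j)\|_*\le Cd_j,\qquad \Big|\int\chi_jE\,d\tau-\E(\bar w_j)\Big|\le Cd_j^2,
\end{equation}
and
\begin{equation}\label{eq:close}
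\sup_{j\le\tau\le j+1}\big(\|w(\tau)-\bar w_j\|_V+\|w_\tau(\tau)\|_2\big)\to0\qquad(j\to\infty).
\end{equation}
\end{proposition}

\begin{proof}
Let $v=w-\bar w_j$ on $[j,j+1]$. Then $\|v\|_2\le d_j$, $\|g\|_2\le Cd_j$, and $\int\chi_jv\,d\tau=0$.

Pair \eqref{eq:KG} with $\chi_jv$ and integrate in $\tau$. After one integration by parts, the terms containing $w_{\tau\tau}$, $w_\tau$ and $g$ are $O(d_j^2)$. Since $v$ has mean zero, we may subtract $L\bar w_j$ and $f(\bar w_j)$ in the remaining terms. Hence
\[
\int\chi_j\|v\|_V^2\le Cd_j^2+\int\chi_j\la f(w)-f(\bar w_j),v\ra\le Cd_j^2+C\int\chi_j\|v\|_{p+1}^2 .
\]
By \eqref{eq:interp} and Young's inequality, $C\|v\|_{p+1}^2\le\frac12\|v\|_V^2+C'\|v\|_2^2$. So
\begin{equation}\label{eq:v}
\int\chi_j\|v\|_V^2\,d\tau\le Cd_j^2 .
\end{equation}
Averaging \eqref{eq:KG} gives
\[
\E'(\bar w_j)=\int\chi_j\big(f(w)-f(\bar w_j)+g\big)d\tau+\int(\chi_j'-2\sigma\chi_j)w_\tau\,d\tau .
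\]
With \eqref{eq:v} this proves the first bound in \eqref{eq:avg}. For the second, expand $\E(w)$ about $\bar w_j$. The linear term has mean zero, and the remainder is controlled by \eqref{eq:v}.

Finally, let $\tau\in[j,j+1]$. By Lemma \ref{lem:slow} and \eqref{eq:v},
\[
\|\vec w(\tau)\|^2=\int\chi_j\|\vec w\|^2+o(1)=\|\bar w_j\|_V^2+o(1).
\]
By \eqref{eq:avg} and \eqref{eq:interp}, $\la L\bar w_j,v(\tau)\ra=\la f(\bar w_j),v(\tau)\ra+o(1)=o(1)$. These two relations give $\|v(\tau)\|_V^2+\|w_\tau(\tau)\|_2^2=o(1)$, uniformly in $\tau$.
\end{proof}

\section{A gradient inequality}

Call $(v_j)\subset V$ a \emph{Palais--Smale sequence at level $\ell$} if it is bounded, $\E'(v_j)\to0$ in $V^*$, and $\E(v_j)\to\ell$. The following lemma is standard; for $\mu=0$ see \cite{BS}. We include the short proof, which covers both nonlinearities.

\begin{lemma}\label{lem:PS}
Along a subsequence, $v_j-\sum_{i=1}^JQ^i\circ\Lambda_j^i\to0$ in $V$, with $J\ge0$ and with profiles and isometries as in Theorem \ref{thm:odd}. Moreover $\ell=\sum_i\E(Q^i)$. If $\mu>0$, a subsequence converges in $V$.
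\end{lemma}

\begin{proof}
If $\mu>0$, use $v_j=L^{-1}f(v_j)+o(1)$ and the compact embedding.

Let $\mu=0$. Suppose that $J\ge0$ profiles with mutually diverging centers have been found, such that $Q^i$ is the weak limit of $v_j\circ(\Lambda_j^i)^{-1}$. Let $\Sigma_j=\sum_iQ^i\circ\Lambda_j^i$ and $\rho_j=v_j-\Sigma_j$. Then
\[
\|v_j\|_V^2=\sum_i\|Q^i\|_V^2+\|\rho_j\|_V^2+o(1).
\]
By \eqref{eq:ball}, $\|\rho\|_{p+1}^{p+1}\le C\|\rho\|_V^2\sup_B\|\rho\|_{L^{p+1}(B)}^{p-1}$, where $B$ runs over unit balls. So if $\rho_j\not\to0$ in $L^{p+1}$, then along a subsequence a translate of $\rho_j$ has a nonzero weak limit. The new centers diverge from the old ones, and the limit is also the weak limit of the same translate of $v_j$. By local compactness it is a profile.

Since profiles have norm at least $M_0$, this process stops, and then $\rho_j\to0$ in $L^{p+1}$. Approximating the $Q^i$ by compactly supported functions shows that $\E'(\Sigma_j)\to0$ and $\E(\Sigma_j)\to\sum_i\E(Q^i)$. Hence $L\rho_j=f(v_j)-f(\Sigma_j)+o(1)\to0$ in $V^*$.
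\end{proof}

\begin{proposition}\label{prop:grad}
Let $f(v)=|v|^p$, and let $(v_j)$ be a Palais--Smale sequence at level $\ell$. There are $C>0$ and $\beta\in(1,2]$ such that for all large $j$
\begin{equation}\label{eq:grad}
\E(v_j)-\ell\le C\|\E'(v_j)\|_*^\beta .
\end{equation}
\end{proposition}

If this failed, we could choose $j_i\uparrow\infty$ with $\E(v_{j_i})-\ell>i\|\E'(v_{j_i})\|_*^{1+1/i}$. No subsequence of $(v_{j_i})$ would satisfy \eqref{eq:grad} for any $C$ and $\beta$. It therefore suffices to prove \eqref{eq:grad} along a subsequence, and we may assume the conclusion of Lemma \ref{lem:PS}.

If $v_j\to0$, then $\ell=0$ and $\E(v_j)\le\|v_j\|_V^2\le4\|\E'(v_j)\|_*^2$ for large $j$. So we assume that at least one profile is present.

\subsection{The case $\mu>0$}

Here $v_j\to Q$ in $V$, where $Q$ is a profile, and $\ell=\E(Q)$. The operator $K=pL^{-1}Q^{p-1}$ is compact and self-adjoint on $V$. Let $\Pi$ be the $V$-orthogonal projection onto the finite dimensional space $\mathcal K=\ker(I-K)$, and put
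\[
\Psi(v)=L^{-1}\E'(v)+\Pi(v-Q).
\]
This map is $C^1$ on $V$, $\Psi(Q)=0$, and $\Psi'(Q)=I-K+\Pi$ is invertible. So $\Psi$ has a $C^1$ local inverse.

\emph{Analyticity.} We claim that $\Gamma(\xi)=\E(\Psi^{-1}(\xi))$ is real analytic for $\xi\in\mathcal K$ near $0$. Let $\mathcal V$ be the Banach space of continuous $v\in V$ with norm $\|v\|_V+\sup|v|/Q<\infty$. By elliptic regularity and Lemma \ref{lem:comp}(ii),(iii), we have $\mathcal K\subset\mathcal V$.

Since $L^{-1}Q^p=Q$ and $L^{-1}$ preserves positivity, $\phi\mapsto L^{-1}(Q^p\phi)$ maps bounded continuous functions boundedly into $\mathcal V$. For $\sup|h|/Q<1$,
\[
f(Q+h)=Q^p(1+h/Q)^p,\qquad f(Q+h)(Q+h)=Q^{p+1}(1+h/Q)^{p+1}.
\]
The binomial series shows that $\Psi:\mathcal V\to\mathcal V$ and $\E:\mathcal V\to\R$ are analytic near $Q$.

Next, $\Psi'(Q)$ is invertible on $\mathcal V$. Given $h\in\mathcal V$, let $v\in V$ solve $(I-K+\Pi)v=h$. Then $\zeta=Kv=v-h+\Pi v$ satisfies
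\[
L\zeta=pQ^{p-1}\zeta+pQ^{p-1}(h-\Pi v).
\]
By elliptic regularity $\zeta$ is continuous, and Lemma \ref{lem:comp}(ii),(iii) give $|\zeta|\le CQ$. Thus $v\in\mathcal V$.

By the analytic inverse function theorem, $\Psi$ has an analytic local inverse in $\mathcal V$. It agrees with the inverse in $V$ on a neighborhood of $0$ in $\mathcal K$. This proves the claim. The classical \L ojasiewicz inequality now gives $\beta\in(1,2]$ with
\[
|\Gamma(\xi)-\Gamma(0)|\le C|\nabla\Gamma(\xi)|^\beta\qquad\text{for }\xi\text{ near }0 .
\]

\emph{Reduction.} For $v$ near $Q$ in $V$, let $\xi=\Pi(v-Q)$ and $\tilde v=\Psi^{-1}(\xi)$. Then $\Psi(v)-\Psi(\tilde v)=L^{-1}\E'(v)$, so $\|v-\tilde v\|_V\le C\|\E'(v)\|_*$. Consequently
\[
|\nabla\Gamma(\xi)|\le C\|\E'(\tilde v)\|_*\le C\|\E'(v)\|_*,\qquad |\E(v)-\Gamma(\xi)|\le C\|\E'(v)\|_*^2 .
\]
Since $\Gamma(0)=\ell$, inequality \eqref{eq:grad} follows.

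\subsection{The case $\mu=0$}

By Lemma \ref{lem:comp}(iii) and Proposition \ref{prop:MS}, all profiles are translates of $Q_o$. Thus $\ell=J\E(Q_o)$ and
\[
v_j=\Sigma_j+e_j,\qquad \Sigma_j=\sum_{i=1}^JQ_{z^i_j},\qquad \|e_j\|_V\to0,
\]
where the mutual distances of the $z_j^i$ tend to infinity. Minimize $\|e_j\|_V$ over centers within distance $1$ of the given ones. For large $j$ the minimum is attained in the interior. We may therefore assume that $e_j$ is $V$-orthogonal to the derivatives of each $Q_{z_j^i}$ with respect to its center.

\emph{The remainder.} We claim that for large $j$
\begin{equation}\label{eq:ej}
\|e_j\|_V\le C\|\E'(v_j)-\E'(\Sigma_j)\|_* .
\end{equation}
If not, then along a subsequence $h_j=e_j/\|e_j\|_V$ satisfies $Lh_j-p\Sigma_j^{p-1}h_j\to0$ in $V^*$, by the uniform continuity of $\E''$. Move $z_j^i$ to $o$ by an isometry. Any weak limit of $h_j$ then lies in the kernel of $L-pQ_o^{p-1}$. By Proposition \ref{prop:MS} it is also orthogonal to that kernel, so it vanishes. Therefore $\int Q_{z_j^i}^{p-1}h_j^2\,dm\to0$ for each $i$. It follows that
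\[
1=\|h_j\|_V^2=p\int\Sigma_j^{p-1}h_j^2\,dm+o(1)\to0,
\]
which is absurd. Taylor's formula and \eqref{eq:ej} now give
\begin{equation}\label{eq:taylor}
\E(v_j)\le\E(\Sigma_j)+C\|\E'(\Sigma_j)\|_*^2+C\|\E'(v_j)\|_*^2 .
\end{equation}

\emph{The interaction.} Drop the index $j$, write $Q_i=Q_{z^i}$, and set
\[
\theta_i=\frac{Q_i}{\Sigma},\qquad\Theta=\sum_i\theta_i(1-\theta_i)\in[0,1],\qquad I=\int\Sigma^{p+1}\Theta\,dm .
\]
Using $LQ_i=Q_i^p$ and $\sum_i\theta_i=1$, we compute
\begin{align*}
\ell-\E(\Sigma)&=\frac1{p+1}\int\Big(\Sigma^{p+1}-\sum_iQ_i^{p+1}\Big)dm-\frac12\sum_i\int Q_i^p(\Sigma-Q_i)\,dm\\
&=\frac1{p+1}\int\Sigma^{p+1}\sum_i\theta_i\,\varphi(\theta_i)\,dm,
\end{align*}
where $\varphi(\theta)=1+\frac{p-1}2\theta^p-\frac{p+1}2\theta^{p-1}$. We have $\varphi(1)=0$, and
\[
\varphi'(\theta)=\frac{p-1}2\theta^{p-2}(p\theta-p-1)<0\qquad\text{on }(0,1].
\]
Hence $\varphi(\theta)\ge c(1-\theta)$ on $[0,1]$, and
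\begin{equation}\label{eq:attract}
\ell-\E(\Sigma)\ge cI .
\end{equation}
In particular $I\to0$ as $j\to\infty$. On the other hand,
\[
|\E'(\Sigma)|=\Sigma^p\sum_i\theta_i(1-\theta_i^{p-1})\le C\Sigma^p\Theta .
\]
Since $\Theta\le1$ and $p>1$,
\[
\|\E'(\Sigma)\|_*^2\le C\|\Sigma^p\Theta\|_{(p+1)/p}^2\le CI^{2p/(p+1)}=o(I).
\]
Combining this with \eqref{eq:taylor} and \eqref{eq:attract} yields \eqref{eq:grad} with $\beta=2$. Proposition \ref{prop:grad} is proved.\qed

\section{Proof of Theorem \ref{thm:KG}}

\paragraph{Part (a).}
By Propositions \ref{prop:bdd} and \ref{prop:avg}, $(\bar w_j)$ is a Palais--Smale sequence at level $E_\infty$. Given $\tau_j\to\infty$, apply Lemma \ref{lem:PS} to the averages indexed by the integer parts of the $\tau_j$, and use \eqref{eq:close}.

\paragraph{Part (b).}
We have $|\la g,w_\tau\ra|\le\sigma\|w_\tau\|_2^2+Ce^{-2\tau}$. So for $\tau\in[j,j+1]$, identity \eqref{eq:energy} gives
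\[
\sigma\int_{j+1}^\infty\|w_\tau\|_2^2\le E(\tau)-E_\infty+Ce^{-2j}.
\]
Average this against $\chi_j$, and put $S_j=\sum_{i\ge j}d_i^2$. By \eqref{eq:avg} and Proposition \ref{prop:grad}, for large $j$,
\[
cS_j\le\E(\bar w_j)-E_\infty+Cd_j^2\le Cd_j^\beta .
\]
Let $\gamma=1-1/\beta\in(0,\frac12]$. By concavity,
\[
S_j^\gamma-S_{j+1}^\gamma\ge\gamma S_j^{-1/\beta}d_j^2\ge c\,d_j .
\]
Thus $\sum d_j<\infty$, and so $\int^\infty\|w_\tau\|_2\,d\tau<\infty$.

It follows that $w(\tau)$ converges in $L^2(dm)$ to some $Q$. By \eqref{eq:interp} and boundedness, it also converges in $L^{p+1}$. Then $\bar w_j=L^{-1}f(\bar w_j)+o(1)$ converges to $Q$ in $V$, and $LQ=f(Q)$. By \eqref{eq:close}, $\vec w(\tau)\to(Q,0)$.

\paragraph{Part (c).}
Fix $0<\eta<k_0-k$, so that $\eta<\sigma$. The operator
\[
L_\eta=L-2\sigma\eta+\eta^2=-\Delta_m-(k+\eta)(N-1-k-\eta)
\]
is coercive by Lemma \ref{lem:coer}. Put
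\[
E_\eta=E+\eta y'+2\eta(\eta-\sigma)y=\frac12\|w_\tau+\eta w\|_2^2+\frac12\la L_\eta w,w\ra-\frac{P(w)}{p+1}.
\]
Since $\vec w\to0$, the quantity $E_\eta$ is comparable to $\|\vec w\|^2$ for large $\tau$. From \eqref{eq:energy} and \eqref{eq:virial},
\[
E_\eta'+2\eta E_\eta=-2(\sigma-\eta)\|w_\tau+\eta w\|_2^2+\eta\frac{p-1}{p+1}P(w)+\la g,w_\tau+\eta w\ra .
\]
The right side is at most $C(\|\vec w\|^{p-1}+e^{-\tau})E_\eta=o(1)E_\eta$. Hence $\|\vec w\|\le Ce^{-\eta'\tau}$ for every $\eta'<\eta$. As $\eta$ was arbitrary, the proof is complete.\qed

\section{Proof of Theorem \ref{thm:phase}}

In this section $f(u)=|u|^p$.

\paragraph{The set $\mathcal D$ is open.}
As long as $\|\vec w\|\le M_0/2$, inequality \eqref{eq:M0} shows that $E$ is comparable to $\|\vec w\|^2$, and \eqref{eq:energy} gives $E'\le Ce^{-\tau}E$. So there is $\delta_0>0$ such that $\|\vec w(\tau_2)\|<\delta_0$ at some $\tau_2\ge\tau_0$ implies $\|\vec w\|\le M_0/2$ afterwards.

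By Lemma \ref{lem:local}, $w$ is then global in $\tau$. For large $t$, the time slices of the support of $u$ lie in $\{\tau>\tau_2\}$. Thus $w$ extends $u$ to a global solution. It cannot converge to a profile, so it is of type (D). Every solution of type (D) satisfies $\|\vec w(\tau_2)\|<\delta_0$ for some $\tau_2$, and by Lemma \ref{lem:local}(iii) so do solutions with nearby data. Clearly $0\in\mathcal D$.

\paragraph{The set $\mathcal B$ is nonempty.}
In this paragraph norms are taken on $\R^n$. Let
\[
e(t)=\frac12\|\p_tu\|_{L^2}^2+\frac12\|\nabla u\|_{L^2}^2-\frac1{p+1}\int|u|^pu\,dx,\qquad y_0=\frac12\|u\|_{L^2}^2 .
\]
Then $e'=-\frac\mu t\|\p_tu\|_{L^2}^2$, and
\begin{equation}\label{eq:flatvir}
y_0''+\frac\mu ty_0'=\frac{p+3}2\|\p_tu\|_{L^2}^2+\frac{p-1}2\|\nabla u\|_{L^2}^2-(p+1)e .
\end{equation}
By Lemma \ref{lem:levine} with $b=\mu/t$, a global solution has $e(t)\ge0$ for all $t$. If $\int|u_0|^pu_0>0$, the data $\ve(u_0,u_1)$ have negative energy for large $\ve$, and so belong to $\mathcal B$.

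\paragraph{The set $\mathcal S$ is nonempty.}
We take $t_*=0$, so that $g=0$, and use a shooting argument between the potential wells of Payne and Sattinger \cite{PS}. Let $E_*=\frac{p-1}{2(p+1)}M_0^2$. By \eqref{eq:M0},
\begin{equation}\label{eq:barrier}
\|w\|_V=M_0\quad\Longrightarrow\quad E\ge E_* .
\end{equation}
Let $\delta>0$ be small. Choose a near extremal $\phi\in C_c^\infty(\HH^n)$ of \eqref{eq:M0} with
\[
\phi\ge0,\qquad\|\phi\|_V^2=P(\phi),\qquad E_*\le\E(\phi)\le E_*+\delta .
\]
For $\lambda\in[\frac12,\frac32]$, solve \eqref{eq:KG} with $\vec w(0)=(\lambda\phi,0)$. Then $E(0)\le E_*+\delta$.

Let $A_-$, respectively $A_+$, be the set of $\lambda$ for which at some time $E<E_*$ and $\|w\|_V<M_0$, respectively $\|w\|_V>M_0$. Both sets are relatively open. They are disjoint by \eqref{eq:barrier}, since $E$ is nonincreasing. For small $\delta$ we have $\frac12\in A_-$ and $\frac32\in A_+$. Hence some $\lambda$ lies in neither set. For this $\lambda$, on the whole interval of existence,
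\[
E_*\le E\le E_*+\delta,\qquad 2\sigma\int\|w_\tau\|_2^2\le\delta .
\]

We claim that $\|\vec w\|<2M_0$ if $\delta$ is small. Otherwise let $\tau_1$ be the first time with $\|\vec w\|=2M_0$. By Lemma \ref{lem:slow}, $\|\vec w\|^2\ge4M_0^2-o(1)$ on $[\tau_1-1,\tau_1]\cap[0,\infty)$, where $o(1)\to0$ as $\delta\to0$. Since $\|\vec w(0)\|\le\frac32M_0+o(1)$, we must have $\tau_1>1$. On $[\tau_1-1,\tau_1]$, identity \eqref{eq:virial} then gives
\[
z'\ge\frac{3(p-1)}2M_0^2-o(1).
\]
But with $\tilde\chi=\chi(\cdot-\tau_1+1)$,
\[
\int\tilde\chi z'=\int(2\sigma\tilde\chi-\tilde\chi')\la w,w_\tau\ra=O(\delta^{1/2}).
\]
This contradiction proves the claim. So $w$ is global. Since $E\ge E_*$, Theorem \ref{thm:KG}(b) shows that $w$ converges to a profile.

If $\phi$ is supported in $\{r\le r_0\}$, then $u=e^{-k\tau}w$ is supported in $\{t-|x|\ge e^{-r_0}\}$. For $t\ge t_1:=2e^{r_0}$, a neighborhood of this set lies in $\{\tau\ge0\}$. By Lemma \ref{lem:local}(ii), the extension of $u$ by zero is an energy solution on $[t_1,\infty)\times\R^n$. The rescaled solution $t_1^ku(t_1t,t_1x)$ has data in $X_1$ at $t=1$ and is of type (S). Part (a) is proved.

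\paragraph{Part (b).}
Here $\mu>0$. We show that, for each $T$, global solutions with data in a bounded subset of $X_R$ are uniformly bounded in $H^1\times L^2$ on $[1,T]$.

Since $e\ge0$, we have $\mu\int_1^\infty t^{-1}\|\p_tu\|_{L^2}^2\,dt\le e(1)$. This bounds $u$ in $H^1([1,T+1];L^2)$. Multiply \eqref{eq:flatvir} by a cutoff that equals $1$ on $[1,T]$ and vanishes at $T+1$, and integrate. This bounds $u$ in $L^2([1,T];H^1)$. As
\[
\frac d{dt}\|u\|_{H^{1/2}}^2\le2\|u\|_{H^1}\|\p_tu\|_{L^2},
\]
$u$ is bounded in $L^\infty([1,T];H^{1/2})$. By the Sobolev inequality and interpolation,
\[
\int|u|^{p+1}dx\le C\|u\|_{H^{1/2}}^{p+1-\nu}\|u\|_{H^1}^{\nu},\qquad\nu=\max\{0,\,n(p-1)-(p+1)\}.
\]
We have $\nu<2$ because $p<\frac{n+3}{n-1}$. Together with $e(t)\le e(1)$, this gives the uniform bound.

By Lemma \ref{lem:local}, a limit of data in $\mathcal D\cup\mathcal S$ therefore generates a global solution. So $\mathcal B$ is open. A path from $\mathcal D$ to $\mathcal B$ cannot be covered by these two disjoint open sets. Finally, if $\int|u_0|^pu_0>0$, the ray $\ve(u_0,u_1)$ starts in $\mathcal D$ and ends in $\mathcal B$. Its first point outside $\mathcal D$ is not in $\mathcal B$, and hence lies in $\mathcal S$.\qed

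\appendix
\section{Appendix}

We need the usual local theory for two families of spacelike leaves: the slices $\{t={\rm const}\}$ and the hyperboloids $\{\tau={\rm const}\}$. Energy solutions for the second family are defined as for the first.

\begin{lemma}\label{lem:local}
Let $1<p<\frac{n+2}{n-2}$, and take compactly supported $H^1\times L^2$ data on a leaf of either family.
\begin{itemize}
\item[\rm(i)] There is a unique maximal energy solution, and it has finite speed of propagation. If its lifespan is finite, its $H^1\times L^2$ norm is unbounded.
\item[\rm(ii)] Suppose that a compact interval of leaves, of either family, meets the forward domain of influence of the data in a compact subset of the domain of existence. Then the solution is an energy solution on these leaves, and the energy identities hold.
\item[\rm(iii)] For data on $\{t=1\}$ with support in a fixed compact set, the lifespan is lower semicontinuous. The traces on the leaves in {\rm(ii)} depend continuously on the data in $H^1\times L^2$. The same holds for data and traces on hyperboloids when $t_*=0$.
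\end{itemize}
\end{lemma}

\begin{proof}
Let $q=\frac{2(n+1)}{n-1}$ and $q_1=\frac{2(n+1)}{n-2}$. Use the coordinates $(t,x)$ or $(\tau,\sinh r\,\omega)$, and let a dot denote the time derivative. On compact sets the linear operator $\mathcal P$ in \eqref{eq:main} is a wave operator with smooth coefficients. Put $\mathcal N=L^{q'}H^{1/2,q'}$, so that $\mathcal N^*=L^qH^{-1/2,q}$. The local Strichartz estimates \cite{Kap,MSS} for $\mathcal Pu=F$ read
\begin{equation}\label{eq:str}
\|(u,\dot u)\|_{L^\infty(H^1\times L^2)}+\|u\|_{L^{q_1}}+\|u\|_{L^qH^{1/2,q}}+\|\dot u\|_{\mathcal N^*}\le C\big(\|{\rm data}\|_{H^1\times L^2}+\|F\|_{\mathcal N}\big)
\end{equation}
and $\|u\|_{L^q}\le C(\|{\rm data}\|_{H^1\times L^2}+\|F\|_{L^{q'}})$.

Since $(p-1)\frac{n+1}2<q_1$, H\"older's inequality and the fractional chain rule \cite{CW} give, on a time interval $I$ and for some $\delta>0$,
\begin{align*}
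\|f(u)\|_{\mathcal N}&\le C|I|^\delta\|u\|_{L^{q_1}}^{p-1}\|u\|_{L^qH^{1/2,q}},\\
\|f(u)-f(v)\|_{L^{q'}}&\le C|I|^\delta(\|u\|_{L^{q_1}}+\|v\|_{L^{q_1}})^{p-1}\|u-v\|_{L^q}.
\end{align*}
A contraction in the $L^q$ metric, on a ball for the norm in \eqref{eq:str}, proves (i). It also shows that $f(u)\in\mathcal N$, and that solutions with nearby data are bounded in the norm \eqref{eq:str} and close in $L^q$.

For (ii), let $\Omega$ be the region between the initial leaf and another leaf. At each fixed time, $\Omega$ is a ball, the complement of a ball, or trivial. Since $\frac12<\frac1{q'}$, multiplication by $1_\Omega$ is bounded on $\mathcal N$ and $\mathcal N^*$, uniformly in the leaf \cite{St}.

Approximate the data and $f(u)\in\mathcal N$ by smooth data and sources $F_\epsilon$, and let $u_\epsilon$ solve the corresponding linear problems. Apply the linear energy identity in $\Omega$ to $u_\epsilon-u_{\epsilon'}$. The source term is controlled by the pairing of $\mathcal N$ and $\mathcal N^*$, and the flux through a compact spacelike leaf is coercive. So the traces of $u_\epsilon$ converge in $H^1\times L^2$, uniformly over the leaves. Thus the traces of $u$ are continuous. The condition $u\in L^{q_1}_{\rm loc}$ does not depend on the coordinates.

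The nonlinear energy identity for $u_\epsilon$, with a smooth multiplier $X$, has an error of the form $\int_\Omega(F_\epsilon-f(u_\epsilon))Xu_\epsilon$. The first factor is bounded in $\mathcal N$ and tends to $0$ in $L^{q'}$, so it tends weakly to $0$ in $\mathcal N$. The function $1_\Omega Xu_\epsilon$ converges strongly in $\mathcal N^*$. Hence the error tends to $0$, which proves (ii).

For (iii), the bounds above give weak convergence of the traces. By Rellich's theorem the potential energy on the leaf converges. In the energy identity for $\p_t$ in the first case, and for $\p_\tau$ in the second, the remaining terms are the quadratic flux and the dissipation. Both are nonnegative and weakly lower semicontinuous, and their sum converges. So the flux converges, and the traces converge strongly. Iterating over short time intervals completes the proof.
\end{proof}

\begin{thebibliography}{99}\small

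\bibitem{AM} C. Antonini, F. Merle, Optimal bounds on positive blow-up solutions for a semilinear wave equation. Int. Math. Res. Not. (2001), 1141--1167.

\bibitem{BS} M. Bhakta, K. Sandeep, Poincar\'e--Sobolev equations in the hyperbolic space. Calc. Var. Partial Differential Equations 44 (2012), 247--269.

\bibitem{BZ} P. Bizo\'n, A. Zengino\u glu, Universality of global dynamics for the cubic wave equation. Nonlinearity 22 (2009), 2473--2485.

\bibitem{BRS} N. Burq, G. Raugel, W. Schlag, Long time dynamics for damped Klein--Gordon equations. Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017), 1447--1498.

\bibitem{Caz} T. Cazenave, Uniform estimates for solutions of nonlinear Klein--Gordon equations. J. Funct. Anal. 60 (1985), 36--55.

\bibitem{Ch} R. Chill, On the \L ojasiewicz--Simon gradient inequality. J. Funct. Anal. 201 (2003), 572--601.

\bibitem{CW} F. M. Christ, M. I. Weinstein, Dispersion of small amplitude solutions of the generalized Korteweg--de Vries equation. J. Funct. Anal. 100 (1991), 87--109.

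\bibitem{CMY} R. C\^ote, Y. Martel, X. Yuan, Long-time asymptotics of the one-dimensional damped nonlinear Klein--Gordon equation. Arch. Ration. Mech. Anal. 239 (2021), 1837--1874.

\bibitem{DA} M. D'Abbicco, The threshold of effective damping for semilinear wave equations. Math. Methods Appl. Sci. 38 (2015), 1032--1045.

\bibitem{DLR} M. D'Abbicco, S. Lucente, M. Reissig, A shift in the Strauss exponent for semilinear wave equations with a not effective damping. J. Differential Equations 259 (2015), 5040--5073.

\bibitem{DZ} R. Donninger, A. Zengino\u glu, Nondispersive decay for the cubic wave equation. Anal. PDE 7 (2014), 461--495.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation. Geom. Funct. Anal. 27 (2017), 798--862.

\bibitem{DKM} T. Duyckaerts, C. Kenig, F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation. Camb. J. Math. 1 (2013), 75--144.

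\bibitem{DN} T. Duyckaerts, G. Negro, Global solutions with asymptotic self-similar behaviour for the cubic wave equation. Comm. Math. Phys. 405 (2024).

\bibitem{DY} T. Duyckaerts, J. Yang, Blow-up of a critical Sobolev norm for energy-subcritical and energy-supercritical wave equations. Anal. PDE 11 (2018), 983--1028.

\bibitem{Fe} E. Feireisl, Finite energy travelling waves for nonlinear damped wave equations. Quart. Appl. Math. 56 (1998), 55--70.

\bibitem{FS} E. Feireisl, F. Simondon, Convergence for semilinear degenerate parabolic equations in several space dimensions. J. Dynam. Differential Equations 12 (2000), 647--673.

\bibitem{GS} D. Ganguly, K. Sandeep, Nondegeneracy of positive solutions of semilinear elliptic problems in the hyperbolic space. Commun. Contemp. Math. 17 (2015), 1450019.

\bibitem{GLS} V. Georgiev, H. Lindblad, C. D. Sogge, Weighted Strichartz estimates and global existence for semilinear wave equations. Amer. J. Math. 119 (1997), 1291--1319.

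\bibitem{HZ} M. A. Hamza, H. Zaag, A Lyapunov functional and blow-up results for a class of perturbed semilinear wave equations. Nonlinearity 25 (2012), 2759--2773.

\bibitem{HJ} A. Haraux, M. A. Jendoubi, Convergence of bounded weak solutions of the wave equation with dissipation and analytic nonlinearity. Calc. Var. Partial Differential Equations 9 (1999), 95--124.

\bibitem{HLY} D. He, Q. Li, H. Yin, Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, II. arXiv:2503.19438.

\bibitem{HSZ} D. He, Y. Sun, K. Zhang, Global existence for small amplitude semilinear wave equations with time-dependent scale-invariant damping. arXiv:2501.01670.

\bibitem{IS} M. Ikeda, M. Sobajima, Life-span of solutions to semilinear wave equation with time-dependent critical damping for specially localized initial data. Math. Ann. 372 (2018), 1017--1040.

\bibitem{Kap} L. Kapitanski, Some generalizations of the Strichartz--Brenner inequality. Leningrad Math. J. 1 (1990), 693--726.

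\bibitem{Kav} O. Kavian, Remarks on the large time behaviour of a nonlinear diffusion equation. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987), 423--452.

\bibitem{KW} O. Kavian, F. B. Weissler, Finite energy self-similar solutions of a nonlinear wave equation. Comm. Partial Differential Equations 15 (1990), 1381--1420.

\bibitem{Kaw} T. Kawanago, Asymptotic behavior of solutions of a semilinear heat equation with subcritical nonlinearity. Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 13 (1996), 1--15.

\bibitem{Le} H. A. Levine, Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$. Trans. Amer. Math. Soc. 192 (1974), 1--21.

\bibitem{LWY} Q. Li, D. Wang, H. Yin, Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, I. arXiv:2503.18677.

\bibitem{LY1} Q. Li, H. Yin, Global small data weak solutions of 2-D semilinear wave equations with scale-invariant damping, III. arXiv:2507.08274.

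\bibitem{LY2} Q. Li, H. Yin, Global existence of small data solutions to 3-D semilinear Euler--Poisson--Darboux equations, and II. arXiv:2607.04575, arXiv:2611.33968.

\bibitem{MS} G. Mancini, K. Sandeep, On a semilinear elliptic equation in $\HH^n$. Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008), 635--671.

\bibitem{MZ} F. Merle, H. Zaag, Determination of the blow-up rate for the semilinear wave equation. Amer. J. Math. 125 (2003), 1147--1164.

\bibitem{MSS} G. Mockenhaupt, A. Seeger, C. D. Sogge, Local smoothing of Fourier integral operators and Carleson--Sj\"olin estimates. J. Amer. Math. Soc. 6 (1993), 65--130.

\bibitem{PS} L. E. Payne, D. H. Sattinger, Saddle points and instability of nonlinear hyperbolic equations. Israel J. Math. 22 (1975), 273--303.

\bibitem{Sh} R. Shen, Scattering of solutions to the defocusing energy subcritical semi-linear wave equation in 3D. Comm. Partial Differential Equations 42 (2017), 495--518.

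\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems. Ann. of Math. 118 (1983), 525--571.

\bibitem{St} R. S. Strichartz, Multipliers on fractional Sobolev spaces. J. Math. Mech. 16 (1967), 1031--1060.

\bibitem{Ta} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation. Trans. Amer. Math. Soc. 353 (2001), 795--807.

\end{thebibliography}

\end{document}
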